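\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{classical}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\hcrit}{h_{\rm crit}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\eps}{\varepsilon}

\title[Manning's inequality is generically strict]{Manning's inequality is generically strict\\ for non-Anosov metrics on manifolds\\ with hyperbolic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
Let $M$ be a closed manifold of any dimension whose fundamental group is non-elementary and Gromov-hyperbolic. We prove that, on a $C^2$-open and dense set of Riemannian metrics, the topological entropy of the geodesic flow equals the critical exponent of the fundamental group if and only if the flow is Anosov. The proof rests on a closing lemma for minimizing orbits. The same method proves the $C^2$ case of Ma\~n\'e's conjecture for Tonelli Lagrangians in every dimension.

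\tableofcontents

\section{Introduction}

A closed Riemannian manifold $(M,g)$ comes with two exponential growth rates. One is the topological entropy $\htop(g)$ of its geodesic flow. The other is the critical exponent of $\pi_1(M)$ acting on the universal cover,
\[
\hcrit(g):=\lim_{T\to+\infty}\frac1T\log\#\{\gamma\in\pi_1(M): d(x,\gamma x)\le T\},
\]
also called the volume entropy. They are compared in \cite{Man79,FM82}.

\begin{classical}[Manning, Freire--Ma\~n\'e]
Every smooth metric satisfies $\htop(g)\ge\hcrit(g)$. Equality holds if $g$ has no conjugate points.
\end{classical}

The equality has been extended to non-compact and singular spaces. Otal and Peign\'e \cite{OP04} treat pinched negative curvature, and Liu and Liu \cite{LL26} treat rank one manifolds of non-positive curvature. Cavallucci \cite{Cav24} treats Gromov-hyperbolic spaces in which the distance between lines is convex, under mild assumptions on the group. He also constructs graphs showing that Gromov hyperbolicity alone does not suffice.

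This leaves the converse question: what does equality force? It does not exclude conjugate points, as the product of a hyperbolic surface and a round sphere shows. When $\hcrit=0$, a theorem of Contreras \cite{Con10} says that equality fails on a $C^2$-open and dense set of metrics, and Glasmachers and Knieper \cite{GK11} describe the equality case on the $2$-torus. On any surface the minimizing geodesics have entropy exactly $\hcrit$ \cite{KOS13}. For surface diffeomorphisms in a pseudo-Anosov class the analogous question was studied by Handel \cite{Han88}.

Our main result gives the generic answer for Gromov-hyperbolic groups, in all dimensions. Metrics are $C^\infty$, the space of metrics carries the $C^2$ topology, and a metric is called Anosov if its geodesic flow is.

\begin{theorem}\label{thmA}
Let $M$ be a closed connected manifold whose fundamental group is non-elementary and Gromov-hyperbolic. There is an open set of metrics on $M$, dense in every conformal class, on which
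\[
\htop(g)=\hcrit(g)\quad\Longleftrightarrow\quad g\text{ is Anosov}.
\]
\end{theorem}

So the only stable reason for equality is the classical one.

\begin{corollary}\label{corB}
Let $M$ be as in Theorem \ref{thmA}. A metric is Anosov if and only if $\htop=\hcrit$ on a neighbourhood of it. If $M$ carries no Anosov metric, for instance if it is not aspherical, then $\htop>\hcrit$ on an open and dense set of metrics.
\end{corollary}

Producing some horseshoe is not enough to prove Theorem \ref{thmA}. The new orbits must be combined with a set of minimizing geodesics that already carries all of $\hcrit$. We join the two along a closed geodesic whose lift is minimizing. In dimension at least three the usual variational argument does not provide such a geodesic, because the iterates of a shortest closed geodesic need not be shortest. Creating one by a small perturbation is a form of Ma\~n\'e's conjecture \cite{Mane96}. Our solution also applies to the conjecture in its usual setting.

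\begin{theorem}\label{thmC}
Let $L$ be a smooth Tonelli Lagrangian on a closed manifold $M$ of any dimension. The potentials $V\in C^\infty(M)$ for which $L+V$ has a minimizing measure carried by a periodic orbit or an equilibrium are dense in the $C^2$ topology.
\end{theorem}

Such an orbit can then be made unique and hyperbolic, which is an open condition \cite{CI99}. Figalli and Rifford \cite{FR15} proved density in the $C^1$ topology, and in the $C^2$ topology under a regularity assumption on a critical subsolution. Contreras \cite{Con24}, building on \cite{CFR15}, proved the $C^2$ case on surfaces. We know of no earlier proof of the $C^2$ case in higher dimension.

Several ingredients come from earlier work. Penalizing the distance to an almost optimal periodic orbit, and splitting that orbit where it nearly meets itself, are standard in ergodic optimization \cite{Con16,HLMXZ}. Those arguments use hyperbolicity to find exceptionally good orbits. We avoid this by comparing a competitor, one short piece at a time, with loops made of that piece and an arc of the orbit. We also use Ruggiero's way of creating conjugate points \cite{Rug91}, Mather's minimization through windows \cite{Mat93}, and the idea, going back to Bolotin \cite{Bol78}, of finding homoclinic orbits from the topology of a path space.

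We do not know whether Theorem \ref{thmA} holds for arbitrary fundamental groups, or whether either theorem holds in the $C^k$ topology for $k>2$.

\subsection{Organization of the paper}
Section \ref{sec:prel} fixes the notation and two basic lemmas. Section \ref{sec:closing} contains the closing lemma, and Section \ref{sec:axes} uses it to produce a hyperbolic axis which is the only line with its endpoints. In Section \ref{sec:gain} we show that a non-minimizing homoclinic orbit of this axis forces $\htop>\hcrit$. The last two sections prove Theorems \ref{thmA} and \ref{thmC}.

\section{Preliminaries}\label{sec:prel}

\subsection{The Gromov-hyperbolic cover}
Until the end of Section \ref{sec:A}, $M$ is as in Theorem \ref{thmA} and $n=\dim M$. Let $\Gamma$ be the quotient of $\pi_1(M)$ by its maximal finite normal subgroup, and let $X\to M$ be the cover with deck group $\Gamma$. The critical exponent of $\Gamma$ on $X$ is $\delta:=\hcrit(g)$.

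Geodesics have unit speed and need not minimize. A \emph{segment}, \emph{ray} or \emph{line} is a minimizing geodesic of $X$ defined on a compact interval, a half-line or $\mathbb R$. We use freely the basic geometry of $X\cup\partial X$ \cite{BH99} and the basic theory of hyperbolic sets \cite{FH19}. We need two further facts. The first is Coornaert's estimate \cite{Coo93}: for $o\in X$ and $|\gamma|:=d(o,\gamma o)$,
\begin{equation}\label{coo}
C^{-1}e^{\delta T}\le\#\{\gamma\in\Gamma:|\gamma|\le T\}\le Ce^{\delta T}.
\end{equation}
Second, since $\Gamma$ has no non-trivial finite normal subgroup, it contains an element $a$ of infinite order whose pair of fixed points $\{a^-,a^+\}\subset\partial X$ has stabilizer exactly $\langle a\rangle$ \cite{Ols93,DGO17}. We call such an element \emph{pure}. If $a$ is pure and $\gamma$ sends $a^+$ or $a^-$ into $\{a^-,a^+\}$, then $\gamma\in\langle a\rangle$. In a torsion-free hyperbolic group every non-trivial element is a power of a pure one.

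\subsection{Perturbations along a geodesic}
Jacobi fields are always perpendicular. If $J$ is one and $\zeta_T(t):=\max\{0,1-|t|/T\}$, the index form satisfies
\begin{equation}\label{index}
I(\zeta_TJ)=\int(\zeta_T')^2|J|^2\le\tfrac2T\sup|J|^2 .
\end{equation}
Let $\sigma$ be a geodesic of $M$ which is closed, or homoclinic to a hyperbolic closed geodesic, and let $Z$ be the closure of its image. In the first case $\sigma$ is hyperbolic, and in the second it is transverse, exactly when it has no non-zero bounded Jacobi field. Call $t$ \emph{simple} if, near $\sigma(t)$, the set $Z$ reduces to an arc of $\sigma$ around $t$. Distinct branches of $Z$ are never tangent, so the non-simple times form a closed countable set.

\begin{lemma}\label{pert}
The following hold.
\begin{itemize}
\item[(i)] Let $\chi$ be smooth with compact support in the simple times (taken modulo the period if $\sigma$ is closed). There is $\psi\in C^\infty(M)$, vanishing to first order on $Z$, with $\|\psi\|_{C^2}\le C\|\chi\|_\infty$, such that passing to $(1+\psi)^2g$ adds $\int\chi|Y|^2$ to the index form of $\sigma$. The constant depends only on $g$.
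\item[(ii)] If $\sigma$ has no conjugate points, there are arbitrarily small $\psi\ge0$, vanishing exactly on $Z$, for which $\sigma$ is hyperbolic, respectively transverse, in $(1+\psi)^2g$.
\item[(iii)] Every homoclinic $\sigma$ can be made transverse by an arbitrarily small conformal change that keeps it a homoclinic geodesic.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), use Fermi coordinates $(t,y)$ and put $\psi=\fr\chi(t)|y|^2\beta(|y|/s)$ with $\fr=\tfrac12$, a fixed cut-off $\beta$, and $s$ small.

For (ii), take $\chi\ge0$ small and non-zero. The new index form is at least $\int\chi|Y|^2$, so \eqref{index} excludes bounded Jacobi fields. Then add a small non-negative function that is flat on $Z$ and positive elsewhere.

For (iii), use $z\chi$ with the same $\chi$. The determinant expressing transversality is an entire function of $z$. It does not vanish for non-real $z$, because a solution $J$ decaying at both ends would satisfy $\operatorname{Im}z\int\chi|J|^2=0$. Hence its zeros are isolated.
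\end{proof}

\subsection{Rigid axes}
A line $\ell$ is a \emph{rigid axis} if it is translated by some $b\in\Gamma$, it is the only line from $\ell^-$ to $\ell^+$, and it projects to a hyperbolic closed geodesic. In this case we put $o=\ell(0)$ and
\[
u=\lim_{t\to+\infty}d(\cdot,\ell(-t))-t,\qquad v=\lim_{t\to+\infty}d(\cdot,\ell(t))-t,\qquad F=u+v .
\]

\begin{lemma}\label{rigid}
Let $\ell$ be a rigid axis. The following hold, as do the symmetric statements for $\ell^-$ and $u$.
\begin{itemize}
\item[(i)] Every ray to $\ell^+$ is asymptotic to $\ell$ in $SX$, and $v$ decreases at unit speed along it. As $y\to\ell^+$, $d(y,\cdot)-d(y,o)\to v$ locally uniformly.
\item[(ii)] $F\ge0$ vanishes only on $\ell$. The sets $\{F\le s\}$ lie at bounded distance from $\ell$, and this distance tends to $0$ with $s$.
\item[(iii)] Near $\ell$ the function $v$ is $C^1$, and the graph of $-\nabla v$ is the local weak stable manifold of $\ell$.
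\item[(iv)] No element of $\Gamma$ sends $\ell^+$ to $\ell^-$.
\item[(v)] For all nearby metrics, the continuation of $\ell$ is a rigid axis.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Translating a ray $\xi$ to $\ell^+$ by $b^{-i}$, $i\to+\infty$, gives in the limit only lines from $\ell^-$ to $\ell^+$. So $d(\xi(t),\ell(t+s))\to0$ for some $s$, and then $v(\xi(t))=-s-t$. Let $v'$ be a limit of the normalized distance functions. From every point there is a ray to $\ell^+$ along which $v'$ decreases at unit speed. Hence $v'-v$ equals the constant $\lim(v'(\ell(t))+t)$, and it vanishes at $o$.

(ii) If $F(x)=0$, the rays from $x$ to $\ell^\pm$ form a line, so $x\in\ell$. The rest follows from Gromov hyperbolicity and the $b$-invariance of $F$.

(iii) By (i), $F$ does not increase along rays to $\ell^+$. Rays starting near $\ell$ therefore stay near it, and lie in the local stable manifold. This manifold is a graph over $X$. Indeed, a non-zero stable Jacobi field cannot vanish: extended by zero to the past and smoothed at the corner, it would give a line negative index. So the ray from each nearby point is unique, and (iii) follows.

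(iv) Such an element would exchange $\ell^\pm$, hence reverse $\ell$ and fix a point of it.

(v) By the Morse lemma and translation by $b$, lines from $\ell^-$ to $\ell^+$ for nearby metrics stay uniformly close to $\ell$. The continuation is the only orbit that does so.
\end{proof}

\section{A closing lemma for minimizing geodesics}\label{sec:closing}

Fix a pure element $a$ and let $\hat M=\langle a\rangle\backslash X$. A closed curve $\gamma$ in $\hat M$ has \emph{winding number} $w(\gamma)=k$ if a lift of it joins a point $x$ to $a^kx$. Let $\tau>0$ be the stable translation length of $a$, that is, the infimum of $\len/w$ over curves with $w>0$. The \emph{defect} of $\gamma$ is
\[
e(\gamma):=\len(\gamma)-\tau w(\gamma)\ge0 .
\]
A curve with $w>0$ is \emph{shortest} if it minimizes length among curves with its winding number. It is \emph{optimal} if its defect is zero. The optimal curves are the projections of the lines from $a^-$ to $a^+$ that are translated by a power of $a$.

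\begin{prop}\label{closing}
Every neighbourhood of $g$ contains a conformal metric with an optimal curve.
\end{prop}

\begin{proof}
Assume that $g$ has none, and rescale it so that its injectivity radius is large. Constants $C,c_0,c_1$ depend only on $g$ and $a$. The following facts hold uniformly for metrics in a small neighbourhood $\mathcal V$ of $g$.

\begin{itemize}
\item[(a)] \emph{Bending.} A geodesic arc of length $1$ can be deformed, with fixed endpoints, to pass through any point at distance $d\le\frac14$ from its midpoint. The length increases by at most $Cd^2$.
\item[(b)] All shortest curves lie in a fixed compact set $Y\subset\hat M$.
\item[(c)] There is $\omega>0$ with the following property. Let $c$ be shortest for $g$ and $\gamma$ shortest for a metric in $\mathcal V$, both longer than $1/\omega$. Let $I$ be an arc of $\gamma$, and $I'\ne I$ another lift to $\hat M$ of its projection to $M$. Wherever $I'$ is $\omega$-close to $c$, the sine of the angle between them is at least $\omega$.
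\end{itemize}

Fact (a) is Hessian comparison. Fact (b) is the Morse lemma, since lifts of shortest curves are uniform quasi-geodesics from $a^-$ to $a^+$. Suppose that (c) failed for every $\mathcal V$ and $\omega$. In the limit we would get a line contained in $\tilde Y\cap h\tilde Y$, where $\tilde Y\subset X$ is the preimage of $Y$ and $h\notin\langle a\rangle$. This contradicts purity.

\smallskip
\noindent\emph{Step 1: choice of a curve.} Put $\theta=\frac1{2n}$. We claim that
\begin{equation}\label{pigeon}
\inf\{\len(\gamma)^\theta e(\gamma):w(\gamma)>0\}=0 .
\end{equation}
Cover $Y$ by $Cs^{-n}$ balls of radius $s$. Take a very long shortest curve, so that $e/\len$ is very small, and mark points on it at unit spacing. Some ball contains $m\ge s^n\len/2C$ marked points. Joining them to its centre splits the curve into $m$ loops of length at least $1$. Their mean defect is at most $3s$ and their mean length is $O(s^{-n})$. So one loop has defect at most $9s$ and length $O(s^{-n})$. For small $s$ it has $w>0$, and \eqref{pigeon} follows.

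For $\kappa>0$, let $c$ minimize $\len^\theta\cdot(e+\kappa)$ among closed curves with $w>0$. It exists and is shortest. Write
\[
N=\len(c),\qquad e_0=e(c),\qquad E=e_0+\kappa,\qquad r=e_0/N .
\]
As $\kappa\to0$ we have $E\to0$ by \eqref{pigeon}. Also $N\to\infty$, since $g$ has no optimal curve. Define
\[
B(\gamma):=(1-r)\len(\gamma)-\tau w(\gamma)=e(\gamma)-r\len(\gamma),
\]
so that $B(c)=0$. We have
\begin{equation}\label{record}
B(\gamma)\ge0\qquad\text{if }\len(\gamma)\le N\text{ or }w(\gamma)\le w(c).
\end{equation}
This is clear if $w(\gamma)\le0$. If $w(\gamma)>0$ and $\len(\gamma)\le N$, the choice of $c$ gives $e(\gamma)\ge e_0$. In the remaining case $B(\gamma)\ge B(c)$.

\smallskip
\noindent\emph{Step 2: $c$ stays away from itself.} Suppose that two points of $c$, at distance at least $1$ along $c$, are at distance $d\le\frac14$ in $\hat M$. Bend $c$ at one of them so that it passes through the other. It splits into two loops with total defect at most $e_0+Cd^2$. The shorter loop has length between $\frac12$ and $\frac23N$. If it has $w>0$, its defect is at least $(3/2)^\theta E-\kappa$, by the choice of $c$. Otherwise its defect is at least $\frac12$. In both cases $Cd^2\ge((3/2)^\theta-1)E$. Hence
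\[
d\ge10\rho,\qquad\text{where }\rho^2:=c_0E .
\]
Let $\hat d$ be the distance to $c$ in $\hat M$. It follows that $\hat d^2$ is smooth on $\{\hat d<3\rho\}$, with Hessian bounded by $C$.

\smallskip
\noindent\emph{Step 3: short chords do not help.} Let $\sigma$ be a path with endpoints on $c$. Let $\bar\sigma$ be the loop obtained by following $c$ forward, for a time less than $N$, from the end of $\sigma$ to its start. Since defects are non-negative,
\begin{equation}\label{crude}
B(\bar\sigma)\ge-e_0-r\len(\sigma).
\end{equation}
We claim that for every $S$, once $\kappa$ is small enough,
\begin{equation}\label{chord}
B(\bar\sigma)\ge0\qquad\text{whenever }\len(\sigma)\le S .
\end{equation}
Suppose this fails along a sequence $\kappa\to0$. Shortening $\sigma$ in its homotopy class, we may assume it is a geodesic, of length $s\le S$. By \eqref{record}, $\len(\bar\sigma)>N$ and $j:=w(\bar\sigma)-w(c)>0$. So $\sigma$ runs from $c(0)$ to $c(t)$ with $0<t<s$, after shifting the parameter of $c$. The integer $j$ is the winding number of $\sigma$ followed by $c|_{[0,t]}$ backwards. Hence $j$ is bounded and $s$ is bounded below.

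Now $e(\bar\sigma)<r(N+S)\to0$. Therefore the corner of $\bar\sigma$ at $c(0)$ tends to zero, as otherwise rounding it would make the defect negative. Along a subsequence, $j$ is constant, $s$ and $t$ converge, $c$ converges to a geodesic $c_\infty$, and $\sigma$ converges to $c_\infty|_{[0,s]}$. Then $c_\infty|_{[t,s]}$ is a closed curve of winding number $j>0$. Its defect is $s-t-\tau j=\lim(e(\bar\sigma)-e_0)=0$. This contradicts our assumption on $g$.

\smallskip
\noindent\emph{Step 4: the conformal factor.} Fix a smooth $f$ on $[0,\infty)$ with $f(t)=t^2$ near $0$ and $\min\{t,1\}^2\le f\le1$. For $x\in M$ put
\[
\varphi(x):=\rho^2\prod_{\hat x}f\big(\hat d(\hat x)/\rho\big),
\]
where $\hat x$ runs over the preimages of $x$ in $\hat M$. By (b), the number of factors different from $1$ is bounded by a constant $Q$. So $\varphi$ is smooth, vanishes along $c$, and $\|\varphi\|_{C^2}\le C$. Fix $\eps>0$ small. Then $g':=(1+\eps\varphi)^2g$ lies in $\mathcal V$ and in the prescribed neighbourhood, for every small $\kappa$.

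Let $\gamma$ be a long shortest curve for $g'$. Let $I$ be a unit arc of $\gamma$ on which $\hat d\ge\mu$, where $\mu\le\rho$. We claim that
\begin{equation}\label{window}
\int_I\varphi\ge c_1\mu^2 .
\end{equation}
The factor of $\varphi$ coming from $I$ itself is at least $(\mu/\rho)^2$. Consider another lift $I'$. By (c), $(\hat d^2)''\ge\omega^2$ along $I'$ wherever $\hat d\le2\rho$. So, for $\eta<1$, the set where $\hat d<\eta\rho$ on $I'$ consists of intervals of length at most $3\eta\rho/\omega$, at mutual distance at least $\rho$. Only boundedly many lifts $I'$ come near $c$. For a small constant $\eta$, all these intervals together cover less than half of $I$. On the rest, $\varphi\ge\eta^{2Q}\mu^2$. This proves \eqref{window}.

\smallskip
\noindent\emph{Step 5: $c$ is optimal for $g'$.} Write $\len'$ for length in $g'$. Since $\len'(c)=N$, it suffices to prove
\begin{equation}\label{goal}
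(1-r)\len'(\gamma)\ge\tau w(\gamma)
\end{equation}
for every closed curve $\gamma$. After passing to an iterate, we may assume that $\gamma$ is a very long shortest curve for $g'$.

Let $K$ be a large integer, to be chosen depending on $\eps$ but not on $\kappa$. Divide $\gamma$ into blocks of length between $K$ and $2K$. For the $i$-th block, let $\mu_i$ be the minimum of $\min\{\hat d,\rho\}$ over its points at distance at least $1$ from its ends. Call the block \emph{far} if $\mu_i=\rho$. In each other block, bend $\gamma$ at a point realizing $\mu_i$ so that it passes through the nearest point of $c$. Call the resulting curve $\gamma^*$. Every block keeps at least $K-5$ untouched unit arcs on which $\hat d\ge\mu_i$. By (a) and \eqref{window},
\begin{equation}\label{cut}
\len'(\gamma)+C\sum\mu_i^2\ \ge\ \len'(\gamma^*)\ \ge\ \len(\gamma^*)+\eps c_1(K-5)\sum\mu_i^2 .
\end{equation}

The bending points cut $\gamma^*$ into paths $\sigma$ with endpoints on $c$. The arcs added to form the loops $\bar\sigma$ make up a multiple of $c$, so $B(\gamma^*)=\sum B(\bar\sigma)$. A path containing no far block has length at most $S:=4K+2$, and contributes at least $0$ by \eqref{chord}. A path containing $p\ge1$ far blocks has length at most $7Kp$. Once $N\ge7K$, it contributes at least $-2e_0p$ by \eqref{crude}. Since $e_0\le\rho^2/c_0$, we obtain
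\[
B(\gamma^*)\ge-\frac2{c_0}\sum\mu_i^2 .
\]
If all blocks are far, the same bound follows from $B\ge-r\len$. Together with \eqref{cut}, this gives \eqref{goal} as soon as $\eps c_1(K-5)\ge C+4/c_0$. We choose such a $K$, and then take $\kappa$ small.
\end{proof}

\section{Existence of rigid axes}\label{sec:axes}

An optimal curve may wind several times around $\hat M$, and then it has several lifts with the same endpoints. In this section we pass to a different element of $\Gamma$ to obtain a single line.

Let $c$ be a primitive optimal curve, with winding number $k$. It is simple in $\hat M$, since otherwise splitting it and rounding the corners would give negative defect. Let $\ell$ be a lift and $o=\ell(0)$. The lifts of $c$ are the $k$ disjoint lines $a^i\ell$.

Apply Lemma \ref{pert}(ii) to the projection of $c$ to $M$, with a small function $\psi$. In the new metric $c$ is optimal and hyperbolic, $\tau$ is unchanged, and
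\begin{equation}\label{coerc}
e(\gamma)\ge\tfrac14\int_\gamma\psi\qquad\text{for every closed curve $\gamma$ in $\hat M$}.
\end{equation}
We say that we have \emph{isolated} $c$. These properties survive a further small factor $(1+\psi')^2$ with $\psi'\ge0$ vanishing along $c$.

\begin{lemma}\label{near}
Assume that $c$ is isolated. Consider segments that stay within a given distance of $\ell$ and run towards $a^+$. On such segments $\int\psi$ is bounded. For every $\eta>0$ there is $\beta>0$ such that those of length at least $1/\beta$ with $\int\psi\le\beta$ stay $\eta$-close in $SX$ to a single line $a^i\ell$.
\end{lemma}

\begin{proof}
Such a segment closes up in $\hat M$ to a curve of bounded defect, so \eqref{coerc} gives the first claim. If the second claim failed, a limit would be a ray or a line on which $\psi\equiv0$ and which is contained in no $a^i\ell$. It would lie on a translate of $\ell$, and by purity that translate would be some $a^i\ell$.
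\end{proof}

\begin{prop}\label{axes}
Metrics with a rigid axis are dense in every conformal class.
\end{prop}

\begin{proof}
By Proposition \ref{closing} we may start with an isolated optimal curve $c$. Fix $h\notin\langle a\rangle$. For $i,j\ge0$ put
\[
m(i,j):=d(a^{-i}o,ha^jo)-(i+j)\tau .
\]
These numbers are bounded, because $ha^+\ne a^-$. They do not increase when $i$ or $j$ is increased by $k$. Let $m$ be their infimum, which is also their lower limit as $i,j\to\infty$.

Segments realizing this lower limit subconverge to a line $\sigma$ from $a^-$ to $ha^+$. By Lemma \ref{near}, $\sigma$ is asymptotic to some $a^{i_0}\ell$ in the past and to some $ha^{j_0}\ell$ in the future. Replacing $h$ by $a^{-i_0}ha^{j_0}$ and translating $\sigma$, we may assume $i_0=j_0=0$. Since $d(o,a^io)\ge i\tau$, the discarded ends of the segments can only add to the cost. Hence $m(ki,kj)\to m$ as $i,j\to\infty$.

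The projection of $\sigma$ is homoclinic to that of $c$. Apply Lemma \ref{pert}(ii) to it, with a function $\psi'$. In the new metric $\sigma$ is a transverse line, and we still have $m(ki,kj)\to m$. Every path from $a^{-i}o$ to $ha^jo$ now has length at least $(i+j)\tau+m+\frac12\int\psi'$. We claim:

\smallskip
\noindent$(*)$ \emph{For every $\eta>0$ there is $\beta>0$ with the following property. Suppose $i,j\ge1/\beta$, and a segment with endpoints $\beta$-close to $a^{-i}o$ and $ha^jo$ has length less than $(i+j)\tau+m+\beta$. Then $k$ divides $i$ and $j$, and the segment is $\eta$-close to $\sigma$ in $SX$.}
\smallskip

Indeed, as $\beta\to0$, such segments subconverge to a line from $a^-$ to $ha^+$ on which $\psi'\equiv0$. Up to orientation it is a translate of $\sigma$ or of $\ell$, and purity forces it to be $\sigma$. A long compact part of $\sigma$ already has cost close to $m$. The two remaining ends of the segments therefore close up in $\hat M$ to loops of small defect. By \eqref{coerc} and Lemma \ref{near}, these ends stay close to $\ell$ and to $h\ell$. In particular $a^{-i}o$ and $a^jo$ lie on $\ell$. This proves $(*)$.

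Let $b=ha^P$, where $P$ is a large multiple of $k$. Below, $o(1)$ refers to $P\to\infty$. The translates by $\langle b\rangle$ of $[o,ho]\cup h[o,a^Po]$ form a uniform quasi-geodesic. Let $\lambda$ be any line with the same endpoints. By the Morse lemma and Lemma \ref{near}, for each $q\in\mathbb Z$ the line $\lambda$ passes within $o(1)$ of a point
\[
z_q=b^qha^{j_q}o,\qquad P/3\le j_q\le2P/3 .
\]
We have $d(z_{q-1},z_q)=m(P-j_{q-1},j_q)+(P-j_{q-1}+j_q)\tau$. Since $\lambda$ is minimizing, changing the interior indices $j_q$ in a finite sum $\sum m(P-j_{q-1},j_q)$ cannot lower it by more than $o(1)$ per term.

A term of this sum is $m+o(1)$ if $k$ divides both $j_{q-1}$ and $j_q$. Otherwise, by $(*)$, it exceeds $m$ by a fixed positive amount. Consider a maximal run of indices $j_q$ not divisible by $k$, or a long part of an infinite run. Replacing them by multiples of $k$ would lower the sum too much. So every $j_q$ is a multiple of $k$.

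By $(*)$ again, between $z_{q-1}$ and $z_q$ the line $\lambda$ stays $o(1)$-close to $b^q\sigma$. Thus all lines with the endpoints of $b$ shadow the same periodic pseudo-orbit. This pseudo-orbit lies in the closure of the transverse homoclinic orbit $\sigma$, which is a hyperbolic set. By expansivity there is only one such line. It is therefore $b$-invariant, and it is hyperbolic.
\end{proof}

\section{Homoclinic orbits and the critical exponent}\label{sec:gain}

Let $\ell$ be a rigid axis. A geodesic of $X$ is \emph{homoclinic} if it projects to an orbit homoclinic to the closed orbit of $\ell$.

\begin{prop}\label{gain}
If some transverse homoclinic geodesic is not a line, then $\htop(g)>\hcrit(g)$.
\end{prop}

The idea is that a typical segment $[o,\gamma o]$ offers linearly many places where the homoclinic geodesic can be inserted as a detour. The choices can be made independently.

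\begin{proof}
Translate the homoclinic geodesic $\sigma$ so that it runs from $\ell$ to $h\ell$. By Lemma \ref{rigid}(iv), $h\ell^+\ne\ell^-$. Some arc of $\sigma$ is longer than the distance between its endpoints by $2\beta>0$.

\smallskip
\noindent\emph{Step 1: windows.} Let $W$ be a small closed $(n-1)$-disc centred at $o$, crossed by $\nabla u$ and $-\nabla v$ in the same direction as by $\ell$. Choose $\eps>0$ with $F\ge3\eps$ on $\partial W$. For a large $P$ put $W^-=b^{-P}W$ and $W^+=hb^PW$. On $W^+$ we write $u,v,F$ for the functions transported by $h$.

By Lemma \ref{rigid}(iii), for $p\in W$ the fibre $S_pX$ is transverse to the weak stable manifold at $-\nabla v(p)$, and symmetrically for the unstable manifold. We apply the inclination lemma and the transversality of $\sigma$. For large $P$ we obtain a smooth family of geodesics $\sigma_{pq}$ from $p\in W^-$ to $q\in W^+$. As $P\to\infty$ they converge to $\sigma$, and their initial and final velocities approach $-\nabla v(p)$ and $\nabla u(q)$, uniformly.

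Let $S(p,q)$ be the length of $\sigma_{pq}$. By the first variation formula, we can fix $P$ so that:
\begin{itemize}
\item $S(\cdot,q)-v$ and $S(p,\cdot)-u$ have oscillation at most $\eps$ on $W^-$ and $W^+$;
\item $\sigma_{pq}$ meets both windows in the positive direction;
\item $S(p,q)\ge d(p,q)+\beta$.
\end{itemize}

By Lemma \ref{rigid}(i), $\ell^-$ has a neighbourhood $U^-$ in $X\cup\partial X$ with the following property. For $x\in U^-\cap X$, the function $d(x,\cdot)-u$ has oscillation at most $\eps$ on $W^-$, and segments from $x$ reach $W^-$ in the positive direction. Choose a neighbourhood $U^+$ of $h\ell^+$ symmetrically, with closure disjoint from that of $U^-$.

Let $D$ be a ball that contains all the $\sigma_{pq}$ and meets every segment from $U^-$ to $U^+$. Let $V^\pm$ be smaller open neighbourhoods of the same two boundary points, with closures in $U^\pm$ and at distance more than $1$ from $D$.

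\smallskip
\noindent\emph{Step 2: sites.} Call $\alpha\in\Gamma$ a \emph{site} of $\gamma\in\Gamma$ if $\alpha^{-1}o\in V^-$ and $\alpha^{-1}\gamma o\in V^+$. A fixed segment $[o,\gamma o]$ meets $\alpha D$ for every site $\alpha$. Only boundedly many translates of $D$ meet a subsegment of given length. Hence we can select a definite proportion of the sites, say $\alpha_1,\dots,\alpha_{m(\gamma)}$, met in this order and at a large fixed spacing. By Gromov hyperbolicity, if the spacing is large enough then for $i<j$
\[
\alpha_jD\subset\alpha_iU^+,\qquad\alpha_iD\subset\alpha_jU^-,\qquad d(\alpha_iD,\alpha_jD)>1 .
\]

Finitely many translates of $V^\pm$ cover $\partial X$. So \eqref{coo} gives $c,T_0>0$ such that, for every $j\ge1$, each of $V^\pm$ contains at least $ce^{\delta jT_0}$ points $\gamma o$ with $(j-1)T_0<|\gamma|\le jT_0$. If $\gamma_\pm o\in V^\pm$, then $\gamma_-^{-1}$ is a site of $\gamma_-^{-1}\gamma_+$. We count the pairs with $|\gamma_-|+|\gamma_+|\le T$ and use \eqref{coo} again. For some $c'>0$ and all large multiples $T$ of $T_0$, we find that
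\begin{equation}\label{mean}
\text{the mean of $m(\gamma)$ over }\{|\gamma|\le T\}\text{ is at least }c'T .
\end{equation}

\smallskip
\noindent\emph{Step 3: detours.} Let $J\subset\{1,\dots,m(\gamma)\}$. Consider the paths from $o$ to $\gamma o$ that follow $\alpha_i\sigma_{p_iq_i}$ for each $i\in J$, in order, and are segments in between. Choose the points $p_i\in W^-$ and $q_i\in W^+$ to minimize the total length, and call the resulting path $c_{\gamma,J}$. Comparison with $[o,\gamma o]$ gives
\[
\len(c_{\gamma,J})\le|\gamma|+C|J| .
\]
As a function of $p_i$ alone, the length differs from $F$ by a function of oscillation at most $2\eps$. So $p_i$ is interior to $W^-$. By the first variation formula, the incoming and outgoing velocities at $p_i$ have the same component tangent to the window. Both cross it positively, so they are equal. The same holds at $q_i$. Hence $c_{\gamma,J}$ is a geodesic.

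\smallskip
\noindent\emph{Step 4: counting.} Fix $\rho>0$ smaller than $1$, than $\beta/2$ and than the injectivity radius of $M$. Suppose that $c_{\gamma,J}$ and $c_{\gamma',J'}$ have lengths in $(N-1,N]$, and that their projections to $M$, extended as geodesics, stay $\rho$-close on $[0,N]$. Then they stay $\rho$-close in $X$. So $d(\gamma o,\gamma'o)\le2$, which leaves boundedly many $\gamma'$ for a given $\gamma$.

Assume moreover that $\gamma=\gamma'$, and let $i\in J$. While $c_{\gamma,J}$ follows its $i$-th detour, $c_{\gamma,J'}$ cannot be minimizing, because $2\rho<\beta$. So that time interval meets a detour of $c_{\gamma,J'}$, with index $i'$ say. Then $d(\alpha_iD,\alpha_{i'}D)\le\rho$, whence $i=i'$. By symmetry, $J=J'$.

Thus a Bowen ball of length $N$ and small fixed radius contains boundedly many of the geodesics with length in $(N-1,N]$. It follows that $\htop(g)\ge s$ whenever the following series diverges:
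\[
\sum_{\gamma,J}e^{-s\len(c_{\gamma,J})}\ \ge\ \sum_\gamma e^{-s|\gamma|}\big(1+e^{-sC}\big)^{m(\gamma)} .
\]
By \eqref{coo}, \eqref{mean} and Jensen's inequality, the terms with $|\gamma|\le T$ contribute at least a constant times $e^{(\delta-s)T}(1+e^{-sC})^{c'T}$. This is unbounded for some $s>\delta$.
\end{proof}

\section{The proof of Theorem \ref{thmA}}\label{sec:A}

Let $\mathcal S$ be the set of metrics having a rigid axis and a transverse homoclinic geodesic that is not a line. It is open by Lemma \ref{rigid}(v), and $\htop>\hcrit$ on it by Proposition \ref{gain}. The set $\mathcal A$ of Anosov metrics is also open. Anosov metrics have no conjugate points \cite{Kli74}, so $\htop=\hcrit$ on $\mathcal A$. It remains to prove that $\mathcal S\cup\mathcal A$ is dense in each conformal class.

Let $\mathcal U$ be a non-empty open subset of a conformal class, disjoint from $\mathcal S$. By Proposition \ref{axes} and Lemma \ref{rigid}(v), we may shrink it so that all its metrics have a rigid axis $\ell$, depending continuously on the metric. By Lemma \ref{pert}(iii),
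\begin{equation}\tag{P}\label{P}
\text{for every metric in $\mathcal U$, every homoclinic geodesic is a line.}
\end{equation}
Fix $g\in\mathcal U$. Let $\Lambda\subset SM$ be the closure of the union of the orbit of $\ell$ and its homoclinic orbits, and let $\tilde\Lambda\subset SX$ be its preimage. By \eqref{P}, $\tilde\Lambda$ consists of lines. We will show that $\Lambda$ is hyperbolic, that $M$ is aspherical, and finally that $\Lambda=SM$.

\begin{lemma}\label{basic}
$\Lambda$ is a hyperbolic basic set, equal to the homoclinic class of $\ell$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ so small that the perturbations of Lemma \ref{pert}(i) with $|\chi|\le\eps$ stay in $\mathcal U$. Suppose that an orbit in $\Lambda$ has a non-zero bounded Jacobi field $J$. By \eqref{index}, for large $T$ the field $Y=\zeta_TJ$ satisfies $I(Y)<\frac\eps2\int_0^1|Y|^2$.

The same inequality holds for a suitable field along a nearby homoclinic orbit. Perturb along that orbit, with $\chi$ supported in $[0,1]$ and $L^1$-close to $-\eps$ there. The orbit remains homoclinic and acquires negative index, contradicting \eqref{P}.

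So the transverse linearized flow over $\Lambda$ has no non-zero bounded orbit. Since $\Lambda$ is chain recurrent, it is hyperbolic by Selgrade's theorem \cite{Sel75}. In particular all homoclinic orbits are transverse, and $\Lambda$ is the homoclinic class. A hyperbolic homoclinic class is transitive and has local product structure, so it is a basic set.
\end{proof}

\begin{lemma}\label{asph}
$M$ is aspherical.
\end{lemma}

\begin{proof}
Suppose that $\pi_j(X)\ne0$ for some $j\ge2$. We construct a homoclinic geodesic from $\ell^-$ to $\ell^+$ other than $\ell$. It cannot be a line, which contradicts \eqref{P}.

For $x,y\in X$, consider the maps from $S^{j-1}$ to the space of paths from $x$ to $y$ that are not null-homotopic. Let $m(x,y)$ be the infimum, over these maps, of the maximal length of a path in the image. The function $m$ is Lipschitz. By the minimax principle, $m(x,y)$ is the length of a geodesic from $x$ to $y$.

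By Sard's theorem, near almost every pair $(x,y)$ the geodesics of bounded length form finitely many smooth families. So for almost every pair there is a geodesic $\sigma$ of length $m(x,y)$ such that
\begin{equation}\label{selector}
dm=\big(-\dot\sigma(\text{start}),\ \dot\sigma(\text{end})\big).
\end{equation}

Let $r>0$ be small. Let $x_t$ and $y_t$ have Fermi coordinates $(-t,\xi)$ and $(t+s,\xi')$ along $\ell$, with $|s|,|\xi|,|\xi'|<r$. By Fubini's theorem we can choose $s,\xi,\xi'$ so that \eqref{selector} holds at $(x_t,y_t)$ for almost every $t$. There are constants $\beta,C>0$, independent of $r$, with
\[
2t+\beta\le m(x_t,y_t)\le2t+C\qquad(t\ge1).
\]
For the upper bound, insert a fixed family of loops at $o$. For the lower bound, note that a path of length at most $2t+\beta$ lies in $\{F\le\beta+3r\}$. By Lemma \ref{rigid}(ii), this set is contained in a contractible tube around $\ell$.

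Hence $\frac d{dt}m(x_t,y_t)\ge2-r$ for some large $t$ at which \eqref{selector} holds. The speeds of $x_t$ and $y_t$ are $1+O(r)$. So the initial and final velocities of the corresponding geodesic $\sigma_r$ are $O(\sqrt r)$-close to $\dot\ell$.

Fix a small $\eta>0$. If $\sigma_r$ stayed $\eta$-close to $\ell$ in $SX$, hyperbolicity of $\ell$ would make it exponentially close away from its ends. Its length would then be $2t+O(\eta+r)<2t+\beta$. So $\sigma_r$ leaves the $\eta$-neighbourhood, and it does so at a time whose distance from both ends tends to infinity as $r\to0$.

Translating by powers of $b$ and passing to a limit, we get a complete geodesic $\sigma\ne\ell$ contained in $\{F\le C+1\}$. The length of any arc of $\sigma$ exceeds the decrease of $v$ along it by at most $C+1$. This excess is additive and non-negative, so it tends to zero at both ends of $\sigma$. Every limit of $b^i\sigma$ as $i\to\pm\infty$ is therefore a line from $\ell^-$ to $\ell^+$, hence is $\ell$. Thus $\sigma$ is homoclinic.
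\end{proof}

In particular $\Gamma=\pi_1(M)$ is torsion-free.

\begin{lemma}\label{twoaxes}
No non-trivial element of $\Gamma$ translates two distinct lines of $\tilde\Lambda$ in the same direction.
\end{lemma}

\begin{proof}
Suppose that $\lambda_1\ne\lambda_2$ are two such lines. Their endpoints are $a^-$ and $a^+$ for a pure element $a$. The line $\lambda_1$ projects to a primitive optimal curve $c$ in $\hat M=\langle a\rangle\backslash X$, with some winding number $k$.

Isolate $c$ as in Section \ref{sec:axes}, by a very small perturbation. The continuation of $\lambda_2$ remains distinct from $\lambda_1$, and both remain homoclinically related to $\ell$. By \eqref{P} the continuation is a line, so it projects to an optimal curve. By \eqref{coerc} it is a lift of $c$. Hence $k>1$.

The shortest curves of winding number $kN+1$ have bounded defect. They cannot stay in a small neighbourhood of $c$ in $S\hat M$, since their winding number is not a multiple of $k$. Letting $N\to\infty$, we obtain a line $\sigma$ which is not a lift of $c$ and has $\int_\sigma\psi<\infty$. By Lemma \ref{near}, its projection to $\hat M$ is homoclinic to $c$, and $\psi\not\equiv0$ on it.

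Make $\sigma$ transverse by Lemma \ref{pert}(ii). The Smale--Birkhoff theorem gives a closed geodesic in $\hat M$, homoclinically related to $c$, that passes through $\{\psi>0\}$. By \eqref{coerc} its lifts are not lines. But it belongs to the homoclinic class of $\ell$, contradicting \eqref{P}.
\end{proof}

\begin{lemma}\label{unique}
For every $\zeta\in\partial X\setminus\{\ell^-\}$, exactly one line of $\tilde\Lambda$ goes from $\ell^-$ to $\zeta$.
\end{lemma}

\begin{proof}
By Lemma \ref{rigid}(i), every line from $\ell^-$ to a point of $\Gamma\ell^+$ is $\ell$ or is homoclinic. Since $\Gamma\ell^+$ is dense in $\partial X$, existence follows by taking limits.

Suppose there are two such lines $\lambda_1\ne\lambda_2$. They stay at bounded distance from each other. Let $\Delta(t)$ be the distance in $SX$ from $\dot\lambda_1(t)$ to the orbit of $\lambda_2$. By Lemma \ref{rigid}(i), $\Delta(t)\to0$ as $t\to-\infty$.

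Assume first that $\Delta(t)\to0$ also as $t\to+\infty$. Take $T$ large. By transitivity, an orbit segment in $\Lambda$ leads from near the projection of $\dot\lambda_1(T)$ to near that of $\dot\lambda_1(-T)$. Append it to $\lambda_1|_{[-T,T]}$ and to the corresponding arc of $\lambda_2$. The two periodic pseudo-orbits are shadowed by lines of $\tilde\Lambda$ that are translated by the same element. These lines are distinct, since $\Delta(0)>0$.

Assume instead that $\Delta(t_i)\ge\eta>0$ for some sequence $t_i\to+\infty$. After passing to a subsequence, there are $\gamma_i\in\Gamma$ such that the pairs $\gamma_i(\dot\lambda_1(t_i),\dot\lambda_2(t_i))$ converge. Apply the closing lemma for hyperbolic sets to both lines on $[t_i,t_j]$, with $j\gg i\gg1$. This gives two distinct lines of $\tilde\Lambda$ translated by $\gamma_j^{-1}\gamma_i$.

Both cases contradict Lemma \ref{twoaxes}.
\end{proof}

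\begin{proof}[Proof of Theorem \ref{thmA}]
The line given by Lemma \ref{unique} depends continuously on $\zeta$. For $\zeta$ near $\ell^+$ it passes near $o$. By Lemma \ref{rigid} it then meets the local strong unstable disc of $\dot\ell(0)$ in exactly one point. Thus a compact neighbourhood of $\ell^+$ in $\partial X$ embeds in the intersection of $\tilde\Lambda$ with this $(n-1)$-dimensional disc.

Since $M$ is aspherical, $\partial X$ has topological dimension $n-1$ \cite{BM91}. So does the neighbourhood, because finitely many of its translates cover $\partial X$. A subset of $\mathbb R^{n-1}$ of dimension $n-1$ has non-empty interior. Hence $\tilde\Lambda$ contains an open subset of the unstable disc. By symmetry it contains an open subset of the stable disc. By local product structure, $\Lambda$ has non-empty interior in $SM$.

A basic set of positive volume for a smooth flow is an attractor \cite[Theorem 5.6]{BR75}. An attractor of a volume-preserving flow is open. Hence $\Lambda=SM$, and $g$ is Anosov by Lemma \ref{basic}. So $\mathcal U\subset\mathcal A$, and $\mathcal S\cup\mathcal A$ is dense in each conformal class.
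\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
If equality holds near $g$, then Anosov metrics are dense near $g$. Having no conjugate points is a closed condition, so no metric near $g$ has conjugate points. By Ruggiero's theorem \cite{Rug91}, the $C^2$-interior of the set of metrics without conjugate points consists of Anosov metrics. The other assertions follow from Theorem \ref{thmA} and \cite{Kli74,FM82}.
\end{proof}

\section{The proof of Theorem \ref{thmC}}\label{sec:C}

Now $M$ is any closed manifold, of dimension $n$. We follow Section \ref{sec:closing}, with period in place of length. The period is not a homotopy invariant, so \eqref{chord} needs a substitute. A first potential will produce a periodic orbit that beats all closed curves of slightly longer period. A second potential will make it minimizing.

Write $A_L(\gamma)$ for the action of a closed curve and $T_\gamma$ for its period. We use the following standard facts \cite{Mat91,Mane96,Fat08}. Constants are uniform over the Lagrangians $L+V$ with $\|V\|_{C^2}\le1$.

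\begin{itemize}
\item[(a)] The minimum of $\int L\,d\mu$ over invariant probability measures equals the infimum of the mean action $A_L(\gamma)/T_\gamma$. A closed curve attaining it is a periodic orbit or an equilibrium, and carries a minimizing measure.
\item[(b)] Minimizers of the action among closed curves of a given period $T\ge1$ are periodic orbits of bounded speed. Such an orbit can be bent, within a unit time interval, so that its central point moves by a distance $d$. This costs at most $Cd^2$ in action.
\item[(c)] Suppose that two such orbits pass through $(x,v)$ and $(x',v')$, with $x$ close to $x'$. Exchanging their futures changes the total action by at most $Cd(x,x')^2-C^{-1}|v-v'|^2$. This is Mather's crossing lemma.
\item[(d)] If the infimum in (a) is $0$, then orbits as in (b) whose action tends to $0$ accumulate only on the Aubry set. This set is compact and invariant, and it is a Lipschitz graph over a subset of $M$. Its periodic orbits and equilibria have zero action.
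\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmC}]
Add a constant to $L$ so that the infimum in (a) is $0$. We may assume it is not attained. By (d), the Aubry set then contains no periodic orbit and no equilibrium. In particular, speeds on it are bounded away from zero.

\smallskip
\noindent\emph{Step 1: a separated orbit.} Put $\theta=\frac1{2n}$. Take minimizers of long period and small mean action, and bend them through the centre of their most visited ball. As in the proof of \eqref{pigeon}, this shows that $\inf T_\gamma^\theta A_L(\gamma)=0$ over closed curves of period at least $1$.

Let $c$ minimize $T_\gamma^\theta(A_L(\gamma)+\kappa)$ over these curves. Put $N=T_c$, $e_0=A_L(c)$ and $E=e_0+\kappa$. As $\kappa\to0$ we have $N\to\infty$ and $E\to0$, so $c$ approaches the Aubry set.

Suppose that two points of $c$, at least a unit time apart, are at distance $d$. Bend $c$ at one of them through the other. This gives two loops of non-negative action and total action at most $e_0+Cd^2$. One of them has period in $[1,N/2]$. So $Cd^2\ge(2^\theta-1)E$. On time intervals of length at most $1$, the curve $c$ is uniformly embedded by (d).

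Hence $c$ has an embedded tubular neighbourhood of radius $3\rho$, where $\rho^2=c_0E$ and $c_0$ is independent of $\kappa$. Let $d_c$ be the distance to $c$, let $f$ be as in Section \ref{sec:closing}, and fix a small $\eps>0$. Put
\[
V:=\eps\rho^2f(d_c/\rho),\qquad L':=L+V .
\]
Then $V$ is smooth and $\|V\|_{C^2}\le C\eps$. The curve $c$ is still an orbit, and $A_{L'}\ge0$ on closed curves.

\smallskip
\noindent\emph{Step 2: a gap in the periods.} Let $\eta>0$ be small, depending on $\eps$ but not on $\kappa$. Let $c'$ minimize the mean action of $L'$ among closed curves with period in $[N/2,(1+\eta)N]$. Since shorter curves can be iterated, $c'$ is also minimal among all closed curves of period at most $(1+\eta)N$.

Comparison with $c$ gives $A_{L'}(c')\le(1+\eta)e_0$. The choice of $c$ gives $A_L(c')\ge e_0-\theta\eta E$. Therefore
\begin{equation}\label{smallV}
\int_{c'}V\le2\eta E .
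\end{equation}
Consider a time at which $d_c\le\rho$ on $c'$. Exchanging futures there merges $c$ and $c'$ into one closed curve, whose action is non-negative. By (c), the velocity of $c'$ differs by $O(\rho)$ from that of $c$ at the nearest point. So $d_c$ changes along $c'$ at speed $O(\rho)$.

By \eqref{smallV}, for large $N$ the curve $c'$ comes within $\rho/4$ of $c$. Going from distance $\rho/4$ to distance $\rho/2$ would take a time bounded below. It would contribute at least $C^{-1}\eps E$ to \eqref{smallV}, which is impossible if $\eta\ll\eps$.

So $c'$ stays in the tube, and its projection to $c$ moves at speed $1+O(\rho)$. Hence $c'$ winds once around the tube, it is embedded, and $T_{c'}=N(1+O(\rho))$. For small $\kappa$ we conclude:
\begin{equation}\label{gap}
c'\text{ minimizes the mean action of $L'$ among periods at most }T_{c'}+S,
\end{equation}
where $S:=\eta N/2$. Note that $S\to\infty$ as $\kappa\to0$.

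\smallskip
\noindent\emph{Step 3: closing.} There is a smooth function $V'$ that vanishes on $c'$ and satisfies
\[
V'\ge\eps d_{c'}^2,\qquad\|V'\|_{C^2}\le C\eps,
\]
with $C$ depending only on $M$. To construct it, glue $d_{c'}^2$ in a thin tube around $c'$ to the square of Whitney's regularized distance \cite[Chapter VI]{Ste70}, and multiply by a constant times $\eps$. Both functions have $j$-th derivatives $O(d_{c'}^{2-j})$ for $j\le2$, so the gluing preserves the bound.

Let $r$ be the mean action of $c'$ for $L'$. Let $\gamma$ minimize the action of $L'+V'$ among closed curves of a given period $T$, a multiple of $S$. For $t\in[0,S]$, bend $\gamma$ at each time $t+jS$ so that it passes through the nearest point of $c'$. Call the result $\gamma^*$.

Each piece of $\gamma^*$ between consecutive bending times closes up along $c'$ to a curve of period at most $T_{c'}+S$. By \eqref{gap}, this curve has mean action at least $r$ for $L'$. The added arcs make up a multiple of $c'$. Summing over the pieces gives $A_{L'}(\gamma^*)\ge rT$. By (b),
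\[
A_{L'+V'}(\gamma)\ \ge\ rT+\int_{G_t}V'(\gamma)-C\sum_jd_{c'}^2\big(\gamma(t+jS)\big),
\]
where $G_t$ is the set of times at which $\gamma$ was not modified. Averaging over $t$ gives
\[
A_{L'+V'}(\gamma)\ \ge\ rT+\Big[\Big(1-\frac1S\Big)\eps-\frac CS\Big]\int_0^Td_{c'}^2(\gamma)\ \ge\ rT
\]
once $\kappa$ is small.

The infimum of the mean action can be computed on periods that are multiples of $S$. Indeed, any closed curve can be iterated many times and then made to wait at a point for a time less than $S$. Hence $c'$ attains this infimum for $L+V+V'$, and by (a) it carries a minimizing measure. Finally $\|V+V'\|_{C^2}\le C\eps$, and $\eps$ is arbitrarily small. Applying this to $L+V_0$ for every smooth $V_0$ proves density.
\end{proof}

\begin{thebibliography}{HLMXZ}
\small
\bibitem[BM91]{BM91} M. Bestvina, G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).
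\bibitem[Bol78]{Bol78} S. Bolotin, \emph{Libration motions of natural dynamical systems}, Vestnik Moskov. Univ. Ser. I Mat. Mekh. (1978).
\bibitem[BR75]{BR75} R. Bowen, D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).
\bibitem[BH99]{BH99} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[Cav24]{Cav24} N. Cavallucci, \emph{Otal--Peign\'e's Theorem for Gromov-hyperbolic spaces}, arXiv:2412.10801.
\bibitem[Con10]{Con10} G. Contreras, \emph{Geodesic flows with positive topological entropy, twist maps and hyperbolicity}, Ann. of Math. 172 (2010).
\bibitem[Con16]{Con16} G. Contreras, \emph{Ground states are generically a periodic orbit}, Invent. Math. 205 (2016).
\bibitem[Con24]{Con24} G. Contreras, \emph{Proof of the $C^2$ Ma\~n\'e's conjecture on surfaces}, preprint, 2024.
\bibitem[CFR15]{CFR15} G. Contreras, A. Figalli, L. Rifford, \emph{Generic hyperbolicity of Aubry sets on surfaces}, Invent. Math. 200 (2015).
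\bibitem[CI99]{CI99} G. Contreras, R. Iturriaga, \emph{Convex Hamiltonians without conjugate points}, Ergodic Theory Dynam. Systems 19 (1999).
\bibitem[Coo93]{Coo93} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).
\bibitem[DGO17]{DGO17} F. Dahmani, V. Guirardel, D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).
\bibitem[Fat08]{Fat08} A. Fathi, \emph{Weak KAM theorem in Lagrangian dynamics}, lecture notes, 2008.
\bibitem[FR15]{FR15} A. Figalli, L. Rifford, \emph{Closing Aubry sets I, II}, Comm. Pure Appl. Math. 68 (2015).
\bibitem[FH19]{FH19} T. Fisher, B. Hasselblatt, \emph{Hyperbolic flows}, EMS, 2019.
\bibitem[FM82]{FM82} A. Freire, R. Ma\~n\'e, \emph{On the entropy of the geodesic flow in manifolds without conjugate points}, Invent. Math. 69 (1982).
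\bibitem[GK11]{GK11} E. Glasmachers, G. Knieper, \emph{Minimal geodesic foliation on $T^2$ in case of vanishing topological entropy}, arXiv:1101.1660.
\bibitem[Han88]{Han88} M. Handel, \emph{Entropy and semi-conjugacy in dimension two}, Ergodic Theory Dynam. Systems 8 (1988).
\bibitem[HLMXZ]{HLMXZ} W. Huang, Z. Lian, X. Ma, L. Xu, Y. Zhang, \emph{Ergodic optimization theory for a class of typical maps}, preprint, 2019.
\bibitem[Kli74]{Kli74} W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. 99 (1974).
\bibitem[KOS13]{KOS13} G. Knieper, C. Ogouyandjou, J. P. Schr\"oder, \emph{Topological entropy of minimal geodesics and volume growth on surfaces}, arXiv:1308.2127.
\bibitem[LL26]{LL26} F. Liu, X. Liu, \emph{Measure of maximal entropy for geodesic flows on noncompact manifolds of nonpositive curvature}, arXiv:2610.37439.
\bibitem[Ma\~n96]{Mane96} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity 9 (1996).
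\bibitem[Man79]{Man79} A. Manning, \emph{Topological entropy for geodesic flows}, Ann. of Math. 110 (1979).
\bibitem[Mat91]{Mat91} J. Mather, \emph{Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. 207 (1991).
\bibitem[Mat93]{Mat93} J. Mather, \emph{Variational construction of connecting orbits}, Ann. Inst. Fourier 43 (1993).
\bibitem[Ols93]{Ols93} A. Yu. Ol'shanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. 3 (1993).
\bibitem[OP04]{OP04} J.-P. Otal, M. Peign\'e, \emph{Principe variationnel et groupes kleiniens}, Duke Math. J. 125 (2004).
\bibitem[Rug91]{Rug91} R. Ruggiero, \emph{On the creation of conjugate points}, Math. Z. 208 (1991).
\bibitem[Sel75]{Sel75} J. Selgrade, \emph{Isolated invariant sets for flows on vector bundles}, Trans. Amer. Math. Soc. 203 (1975).
\bibitem[Ste70]{Ste70} E. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.
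\end{thebibliography}

\end{document}
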